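\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\bh}{\mathbf h}
\newcommand{\id}{\mathrm{id}}
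\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Sym}{Sym}
\title[Convex cocompact groups and the lifting property]{Convex cocompact groups in infinite-dimensional hyperbolic spaces have the lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the full group \(C^*\)-algebra \(C^*(\Gamma)\) has the lifting
property whenever \(\Gamma\) acts convex cocompactly on a real or complex
hyperbolic space, whose dimension may be infinite. This follows from a
stability theorem in the operator norm. After tensoring with a fixed
representation that has an almost invariant vector, every approximate
representation of \(\Gamma\) is close to a representation, with an error
linear in the defect. As an application, we obtain the lifting property
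for amalgams of real or complex hyperbolic manifold groups along totally
geodesic submanifolds.
\end{abstract}

\maketitle

\section{Introduction}
A unital \(C^*\)-algebra \(A\) has the \emph{lifting property} (LP) if each
unital completely positive (u.c.p.) map from \(A\) to a quotient \(D/J\)
comes from a u.c.p.\ map into \(D\). Kirchberg's \emph{local lifting
property} (LLP) asks for this only on finite-dimensional operator systems;
see \cite[Chapter~13]{BO}.

For a countable group \(\Gamma\), the algebra \(C^*(\Gamma)\) has the LP if
\(\Gamma\) is amenable \cite{CE} or free \cite{Kirchberg}, and the property
passes to amalgams over finite subgroups \cite{ES}. Fournier-Facio and
Willett used further permanence results to reach \(3\)-manifold groups,
limit groups and virtually free-by-cyclic groups \cite[Theorem~1.2]{FFW}.
In the other direction, Ioana, Spaas and Wiersma showed that a property
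\((T)\) group with \(H^2(\Gamma,\R)\ne0\) fails the LP \cite{ISW}, so
hyperbolicity is not sufficient. Neither is the Haagerup property, about
which \cite[Question~1.8]{FFW} asked. Indeed, the LLP fails for
\(\F_2\times\F_2\) \cite{Roydor,Ioana,Ma}, and for every product of two
nonamenable groups \cite[Corollary~E]{Roydor2}.

We give a geometric sufficient condition, which implies both hyperbolicity
and the Haagerup property. An isometric action of a finitely generated group
on a real or complex hyperbolic space is \emph{convex cocompact} if its orbit
maps are quasi-isometric embeddings. See \cite{DSU,Xu} for such actions in
infinite dimension, and \cite{MP,Monod} for constructions.

\begin{maintheorem}\label{thm:main}
If \(\Gamma\) acts convex cocompactly on a real or complex hyperbolic space
of finite or infinite dimension, then \(C^*(\Gamma)\) has the LP.
\end{maintheorem}

The basic examples are the cocompact lattices of \(\mathrm{SO}(n,1)\) and
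\(\mathrm{SU}(n,1)\). In infinite dimension the isometry group is not locally
compact, and there is room to glue actions together. This gives the LP for
amalgams over nonamenable subgroups.

\begin{maincorollary}\label{cor:amalgam}
Let \(X_1,X_2,Y\) be closed connected complex hyperbolic manifolds, with
\(Y\) embedded in \(X_1\) and in \(X_2\) as a totally geodesic complex
submanifold. Then the full \(C^*\)-algebra of
\(\pi_1(X_1)*_{\pi_1(Y)}\pi_1(X_2)\) has the LP. The same holds for real
hyperbolic manifolds and totally geodesic isometric embeddings.
\end{maincorollary}

Virtually cyclic groups are amenable, so from now on \(\Gamma\) is a group as
in Theorem~\ref{thm:main} that is not virtually cyclic. Since \(\Gamma\) is
hyperbolic, it has a finite presentation \(\langle S\mid\mathcal R\rangle\).
Let \(\F\) be the free group on \(S\). The \emph{defect} of a homomorphism
\(\pi:\F\to\U(D)\), where \(D\) is a unital \(C^*\)-algebra, is
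\[
 \df(\pi)=\max_{r\in\mathcal R}\|\pi(r)-1\|.
\]
Tensor products of \(C^*\)-algebras are minimal.

\begin{maintheorem}\label{thm:stability}
For every \(\kappa>0\), there are a unitary representation
\(\sigma:\Gamma\to\U(H)\), a unit vector \(\zeta\in H\) with
\(\max_{s\in S}\|\sigma(s)\zeta-\zeta\|<\kappa\), and \(C>0\) with the
following property. For every unital \(C^*\)-algebra \(D\) and every
homomorphism \(\pi:\F\to\U(D)\), there is a homomorphism
\(\rho:\Gamma\to\U(\B(H)\otimes D)\) such that
\begin{equation}\label{eq:stability}
 \|\rho(s)-\sigma(s)\otimes\pi(s)\|\le C\df(\pi)\qquad(s\in S).
\end{equation}
\end{maintheorem}

We take \(\sigma\) from a family \((\sigma_t,H_t)\), \(0<t<t_0\), of
representations on measures of finite energy on the limit set. For a
cocompact lattice, this is the spherical complementary series.
Theorem~\ref{thm:stability} rests on the following vanishing result.

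\begin{maintheorem}\label{thm:vanishing}
Let \(0<t<t_0\), and let \(V\) be a unital \(C^*\)-algebra containing
\(\B(H_t)\) as a unital subalgebra. If \(\Gamma\) acts on \(V\) by
\(*\)-automorphisms extending \(\Ad\sigma_t\), then \(H^2(\Gamma,V)=0\).
\end{maintheorem}

An operator on \(H_t\) may be viewed as a kernel in two boundary points
\(\xi,\eta\). These points determine a geodesic, and a line carries no
\(2\)-form. We push triangles towards this geodesic by a chain map whose
coefficients are functions of \((\xi,\eta)\), acting as Schur multipliers.
The coefficients in degree two are small (Proposition~\ref{prop:small}), and
a column estimate allows us to add them up (Proposition~\ref{prop:column}).

This requires nonanalytic multipliers of \(H_t\). On a finite-dimensional
sphere, spherical harmonics would provide them. In infinite dimension we use
instead that a Gaussian projection of the limit set to \(\R^k\) has
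neighbourhoods of small volume. We deduce that plane waves have polynomially
bounded multiplier norms (Proposition~\ref{prop:waves}).

Several other ingredients are known. The positive definite kernels
\((\cosh d)^{-t}\) go back to Faraut and Harzallah \cite{FH}. Generic
projections of sets of finite box dimension are a standard tool \cite{HK},
and our chain map is built from Whitney forms \cite{Whitney}. The passage
from Theorem~\ref{thm:vanishing} to Theorem~\ref{thm:stability} follows
Kazhdan \cite{Kazhdan} and De~Chiffre, Glebsky, Lubotzky and Thom
\cite{DGLT}. To obtain Theorem~\ref{thm:main}, we turn a homotopy into an
asymptotic lift, as in the work of Manuilov and Thomsen \cite{MT} and of
Shulman \cite{Shulman}.

\section{The construction of the representations}\label{sec:representations}

\subsection{The ball model and the limit set}
Let \(\cH\) be a complex Hilbert space, with inner product linear in the first
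variable, and let \(\mathbf B\) be its open unit ball. For \(u,v\) in the
closed ball and \(y\in\mathbf B\), put
\[
 \beta(u,v)=|1-\langle u,v\rangle|,\qquad
 P_y(u)=\frac{(1-|y|^2)^{1/2}}{\beta(u,y)}.
\]
We have \(|u-v|^2\le2\beta(u,v)\), and \(\beta^{1/2}\) satisfies the triangle
inequality \cite[Proposition~5.1.2]{Rudin}. The complex hyperbolic metric
\(d\) is given by
\[
 \ch(x,y):=\cosh d(x,y)=\frac{\beta(x,y)}{(1-|x|^2)^{1/2}(1-|y|^2)^{1/2}}.
\]
Isometries of a real hyperbolic space extend to its complexification, so we
may assume that \(\Gamma\) acts on \(\mathbf B\). Write \(\dot g=g0\). When a
group element occurs as a point in \(d\), \(\ch\), \(\beta\) or \(P\), it
stands for \(\dot g\). The distance formula shows that \(g\) extends
continuously to the closed ball, and that
\begin{equation}\label{eq:conformal}
 \beta(gu,gv)=P_{g^{-1}}(u)P_{g^{-1}}(v)\beta(u,v),\qquad
 P_{gy}(gu)=\frac{P_y(u)}{P_{g^{-1}}(u)}.
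\end{equation}
It also gives \(P_x(u)\le e^{d(x,y)}P_y(u)\).

Let \(\Lambda\) be the set of accumulation points of \(\Gamma0\) in the unit
sphere. The quantity \(\beta(x,y)\) is comparable to \(e^{-2(x|y)_0}\), where
\((x|y)_0\) is the Gromov product. Hence the orbit map induces a
bi-H\"older homeomorphism from \(\partial\Gamma\), with a visual metric, onto
\((\Lambda,\beta^{1/2})\); see \cite[Chapters~5 and~7]{GH}. Moreover,
\(\partial\Gamma\) is Ahlfors regular of positive dimension \cite{Coornaert}.
Together with the Morse lemma and the exponential bound on growth, this
gives the following facts.
\begin{enumerate}
\item[(G1)] For some \(R>0\), every geodesic from \(0\) to a point of
\(\Gamma0\cup\Lambda\) stays within distance \(R\) of \(\Gamma0\).
\item[(G2)] For some integer \(N\ge1\), we have \(\sum_g\ch(e,g)^{-N}<\infty\).
\item[(G3)] The set \(\Lambda\) is compact. For some \(Q>0\), it is covered by
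\(O(r^{-Q})\) balls of \(\cH\) of radius \(r\), for \(0<r\le1\).
\item[(G4)] There are a probability measure \(\nu\) on \(\Lambda\) and
\(t_0\in(0,1]\) with \(\iint\beta^{-t_0}\,d\nu\,d\nu<\infty\).
\end{enumerate}

\subsection{Measures of finite energy}
Fix \(0<t<t_0\). Unless otherwise stated, the constants implicit in
\(\lesssim\) and \(\approx\) depend only on the action and on \(t\). Write
\((1-z)^{-t/2}=\sum_pa_pz^p\). Then
\begin{equation}\label{eq:coefficients}
 a_p\approx(1+p)^{t/2-1},\qquad a_{p-j}\lesssim(1+j)a_p\quad(0\le j\le p).
\end{equation}
For \(0<r<1\), the kernel
\[
 |1-r\langle\xi,\eta\rangle|^{-t}
 =\sum_{p,q}a_pa_qr^{p+q}\langle\xi,\eta\rangle^p\langle\eta,\xi\rangle^q
\]
is positive definite on \(\Lambda\). It is at most \(2\beta^{-t}\) and tends to
\(\beta^{-t}\) as \(r\to1\). It follows that the complex measures \(\mu\) on
\(\Lambda\) with \(\iint\beta^{-t}\,d|\mu|\,d|\mu|<\infty\) form a vector space
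\(\mathcal E_t\), and that
\[
 \langle\mu,\mu'\rangle_t
 =\iint\beta(\xi,\eta)^{-t}\,d\mu(\xi)\,d\overline{\mu'}(\eta)
\]
converges absolutely and defines a positive semidefinite form on
\(\mathcal E_t\). Let \(H_t\) be the Hausdorff completion. By
\eqref{eq:conformal},
\[
 \sigma_t(g)\mu=g_*\bigl(P_{g^{-1}}^t\,\mu\bigr)
\]
defines a unitary representation of \(\Gamma\) on \(H_t\). By (G4) and
dominated convergence,
\begin{equation}\label{eq:almost-invariant}
 \lim_{t\to0}\langle\sigma_t(g)\nu,\nu\rangle_t=1\qquad(g\in\Gamma).
\end{equation}

Let \(\M\) be the algebra of functions \(f\in C(\Lambda)\) for which
\(M_f:\mu\mapsto f\mu\) is bounded on \(H_t\). It is a Banach algebra for the
norm \(\max(\|f\|_\infty,\|M_f\|)\). Complex conjugation is isometric on
\(\M\), because \(\beta\) is real. So is translation, because
\(\sigma_t(g)M_f\sigma_t(g)^*=M_{f\circ g^{-1}}\).

For kernels on \(\Lambda\), write \(K\preccurlyeq K'\) if \(K'-K\) is positive
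definite.

\begin{lemma}\label{lem:kernel}
Let \(b,b'\) be summable sequences of nonnegative numbers whose convolutions
with \(a=(a_p)\) satisfy \(b*a\le Ba\) and \(b'*a\le B'a\). If
\(f_1,\ldots,f_m\in C(\Lambda)\) and
\[
 \sum_if_i(\xi)\overline{f_i(\eta)}\preccurlyeq K(\xi,\eta)
 :=\sum_{p,q}b_pb'_q\langle\xi,\eta\rangle^p\langle\eta,\xi\rangle^q,
\]
then \(\sum_i\|f_i\mu\|_t^2\le BB'\|\mu\|_t^2\) for every \(\mu\in\mathcal E_t\).
\end{lemma}
\begin{proof}
Multiply the hypothesis by \(|1-r\langle\xi,\eta\rangle|^{-t}\), integrate, and
let \(r\to1\). This gives
\(\sum_i\|f_i\mu\|_t^2\le\iint K\beta^{-t}\,d\mu\,d\bar\mu\). Next replace
\(\langle\xi,\eta\rangle\) by \(r\langle\xi,\eta\rangle\) in
\((BB'-K)\beta^{-t}\). The resulting power series has nonnegative
coefficients, so it is a positive definite kernel. Integrate and let
\(r\to1\) again.
\end{proof}

\subsection{Plane waves}
For \(v\in\cH\), put \(e_v(\xi)=\exp(i\Ree\langle\xi,v\rangle)\). Since
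\(\langle\xi,v\rangle\overline{\langle\eta,v\rangle}
\preccurlyeq|v|^2\langle\xi,\eta\rangle\), Lemma~\ref{lem:kernel} gives
\(\|\langle\cdot,v\rangle\|_\M\lesssim|v|\). Thus \(v\mapsto e_v\) is a
continuous map into \(\M\), of at most exponential growth. Property (G3)
improves this bound.

\begin{proposition}\label{prop:waves}
There is \(n_0\) such that \(\|e_v\|_\M\lesssim(1+|v|)^{n_0}\) for all
\(v\in\cH\).
\end{proposition}
\begin{proof}
Let \(Z\) be a centred real Gaussian process on \(\cH\) with covariance
\(\Ree\langle\cdot,\cdot\rangle\). For \(\lambda>0\) and a bounded random
variable \(w\) on the same probability space, put
\(f(\xi)=\E[we^{i\lambda Z(\xi)}]\). We first show that
\begin{equation}\label{eq:gaussian}
 \|M_{e_vf}\|\lesssim(1+\lambda^2)\,e^{|v|^2/2\lambda^2}\,\|w\|_\infty
 \qquad(v\in\cH).
\end{equation}
By the Cameron--Martin formula, the law of
\(Z+\Ree\langle\cdot,v/\lambda\rangle\) has a density with respect to the law
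of \(Z\), whose \(L_2\)-norm is \(e^{|v|^2/2\lambda^2}\). For finitely many
\(c_j\in\C\) and \(\xi_j\in\Lambda\), Cauchy--Schwarz therefore gives
\[
 \Bigl|\sum_jc_j(e_vf)(\xi_j)\Bigr|^2
 \le\|w\|_\infty^2e^{|v|^2/\lambda^2}\,
 \E\Bigl|\sum_jc_je^{i\lambda Z(\xi_j)}\Bigr|^2.
\]
On the unit sphere,
\(\E e^{i\lambda(Z(\xi)-Z(\eta))}=e^{-\lambda^2(1-\Ree\langle\xi,\eta\rangle)}\).
This is the kernel \(K\) of Lemma~\ref{lem:kernel} when \(b=b'\) is the
Poisson distribution of mean \(\lambda^2/2\). By \eqref{eq:coefficients},
\(b*a\lesssim(1+\lambda^2)a\), which proves \eqref{eq:gaussian}.

We now write the constant function \(1\) as an integral of such functions
\(f\), with little weight on small \(\lambda\). Fix an integer \(k\ge2Q+1\),
and let \(L=(Z_1,\ldots,Z_k)\) consist of independent copies of \(Z\). By
(G3) and Dudley's modulus of continuity \cite{Dudley}, we may assume that
\(L:\Lambda\to\R^k\) is almost surely \(\frac12\)-H\"older. Choose \(C_0\)
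such that its H\"older constant is at most \(C_0\) on an event \(\Omega_0\) of
probability at least \(\frac12\).

Let \(0<\delta\le1\), and take a \(\delta^2\)-dense subset \(\{\xi_j\}\) of
\(\Lambda\) with \(O(\delta^{-2Q})\) points. The union \(U\subset\R^k\) of the
balls of radius \((C_0+1)\delta\) about the points \(L\xi_j\) has volume
\(\lesssim\delta^{k-2Q}\le\delta\). Fix a smooth probability density
\(\vartheta\) supported in the unit ball of \(\R^k\), and put
\(\psi=1_U*\delta^{-k}\vartheta(\cdot/\delta)\). On \(\Omega_0\), we have
\(\psi=1\) on \(L(\Lambda)\). Fourier inversion gives, for \(\xi\in\Lambda\),
\[
 1=\int_{\R^k}f_y(\xi)\,dy,\qquad
 f_y(\xi)=\E\bigl[w_ye^{iy\cdot L\xi}\bigr],\qquad
 w_y=\frac{1_{\Omega_0}\widehat\psi(y)}{(2\pi)^k\,\mathbb P(\Omega_0)}.
\]
Here \(\|w_y\|_\infty\lesssim\delta|\widehat\vartheta(\delta y)|\), and
\(y\cdot L\) has the law of \(|y|Z\).

Put \(u=1+|v|\). Let \(f'\) and \(f''\) be the integrals of \(f_y\) over
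\(|y|\le u\) and \(|y|>u\), respectively. Apply \eqref{eq:gaussian}, with
\(0\) in place of \(v\) in the first range, and integrate. We obtain
\[
 \|M_{f'}\|\lesssim\delta u^{k+2},\qquad
 \|M_{e_vf''}\|\lesssim
 \delta\int(1+|y|^2)|\widehat\vartheta(\delta y)|\,dy\lesssim\delta^{-k-1}.
\]
Take \(\delta=cu^{-k-2}\), with \(c\) so small that \(\|M_{f'}\|\le\frac12\).
Since \(M_{e_v}(1-M_{f'})=M_{e_vf''}\), the result follows with
\(n_0=(k+1)(k+2)\).
\end{proof}

\subsection{A column estimate}
With \(N\) as in (G2), define, for \(h\in\Gamma\),
\begin{equation}\label{eq:peak}
 \varphi_h(\xi)=\Bigl(\frac{1-|\dot h|^2}{\beta(\xi,h)}\Bigr)^{2N}
 =\beta(h^{-1}\xi,h^{-1})^{2N}.
\end{equation}
The second equality follows from \eqref{eq:conformal}.

\begin{proposition}\label{prop:column}
For \(r\ge0\), let \(\Gamma_r=\{h:r\le d(e,h)<r+1\}\). Then
\(\|\sum_{h\in\Gamma_r}M_{\varphi_h}^*M_{\varphi_h}\|\lesssim1\), uniformly
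in \(r\).
\end{proposition}
\begin{proof}
Define \(\varrho\) by \(1-\varrho=\frac12\cosh(r+1)^{-2}\). The kernel
\(K(u,v)=(1-\varrho)^N(1-\varrho\langle u,v\rangle)^{-N}\) is positive definite
on the open ball of radius \(\varrho^{-1/2}\). This ball contains \(\Lambda\)
and the points \(\dot h/\varrho\), \(h\in\Gamma_r\). For \(h,h'\in\Gamma_r\), we
have \(\beta(h,h')\ge2(1-\varrho)\ch(h,h')\). Hence
\(|\varrho-\langle\dot h,\dot h'\rangle|\ge\beta(h,h')/2\), and
\[
 |K(\dot h/\varrho,\dot h'/\varrho)|\le\ch(h,h')^{-N}.
\]
The function \(f_h(u)=(1-|\dot h|^2)^N(1-\langle u,\dot h\rangle)^{-N}\) is
\(K(u,\dot h/\varrho)\) times a scalar of size \(\lesssim1\). By (G2) and the
Schur test, the Gram matrix of \((f_h)_{h\in\Gamma_r}\) in the reproducing
kernel Hilbert space of \(K\) has norm at most some \(C_1\lesssim1\).
Equivalently, \(\sum_hf_h(u)\overline{f_h(v)}\preccurlyeq C_1K(u,v)\).

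The Taylor coefficients \(b_j=(1-\varrho)^N\binom{N+j-1}{j}\varrho^j\) of \(K\)
have sum \(1\), and \(b_j\lesssim(1+j)^{-1}\) uniformly in \(\varrho\).
Splitting the convolution at \(j=p/2\) gives
\[
 (b*a)_p\lesssim a_p+(1+p)^{-1}\sum_{i\le p}a_i\lesssim a_p.
\]
Lemma~\ref{lem:kernel}, with \(b'=(1,0,0,\ldots)\), now gives
\(\sum_h\|f_h\mu\|_t^2\lesssim\|\mu\|_t^2\). In particular
\(\|M_{\bar f_h}\|=\|M_{f_h}\|\lesssim1\). Since \(\varphi_h=\bar f_hf_h\), the
proposition follows.
\end{proof}

\section{Passing to Schur multipliers}\label{sec:schur}
Let \(\A\) be the algebra of functions on \(\Lambda\times\Lambda\) of the form
\begin{equation}\label{eq:projective}
 \Theta(\xi,\eta)=\sum_jf_j(\xi)f'_j(\eta),\qquad
 \sum_j\|f_j\|_\M\|f'_j\|_\M<\infty,
\end{equation}
normed by the infimum of the last sum. It is a commutative Banach algebra,
on which \(\Gamma\) acts isometrically by
\((g\Theta)(\xi,\eta)=\Theta(g^{-1}\xi,g^{-1}\eta)\).

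\begin{lemma}\label{lem:calculus}
Let \(m\ge1\) and \(K>0\). There are \(n\) and \(C\) such that, for all
\(v_1,\ldots,v_m\in\cH\) of norm at most \(K\) and every smooth function \(G\)
supported in the ball of radius \(K\) of \(\C^{2m}\), the function
\[
 \Theta(\xi,\eta)=G\bigl(\langle\xi,v_1\rangle,\ldots,\langle\xi,v_m\rangle,
 \langle\eta,v_1\rangle,\ldots,\langle\eta,v_m\rangle\bigr)
\]
belongs to \(\A\) and satisfies \(\|\Theta\|_\A\le C\|G\|_{C^n}\).
\end{lemma}
\begin{proof}
By Fourier inversion, \(\Theta\) is a constant multiple of
\(\int\widehat G(y)e_{v(y)}(\xi)e_{v'(y)}(\eta)\,dy\). Here \(v(y)\) and
\(v'(y)\) are real linear in \(y\) and have norm at most \(mK|y|\). By
Proposition~\ref{prop:waves}, the integral converges in \(\A\), with the stated
bound if \(n>2n_0+4m\).
\end{proof}

\begin{lemma}\label{lem:module}
Let \(V\) be as in Theorem~\ref{thm:vanishing}. For \(\Theta\) as in
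\eqref{eq:projective}, the formula
\[
 \Theta\cdot X=\sum_jM_{\bar f_j}^*XM_{f'_j}\qquad(X\in V)
\]
makes \(V\) a unital \(\A\)-module. Moreover,
\(\|\Theta\cdot X\|\le\|\Theta\|_\A\|X\|\) and
\(g(\Theta\cdot X)=(g\Theta)\cdot(gX)\).
\end{lemma}
\begin{proof}
Only independence of the expansion needs proof. Suppose that \(\Theta=0\).
Then \(\sum_jf_j(\xi)f'_j=0\) in \(\M\) for every \(\xi\). Hence
\(\sum_j\omega'(f'_j)f_j=0\) for every \(\omega'\in\M^*\), and so
\(\sum_j\omega(f_j)\omega'(f'_j)=0\) for all \(\omega,\omega'\in\M^*\). Taking
matrix coefficients for \(\omega\) and \(\omega'\), we see that the sum in the
statement vanishes when \(X\in\B(H_t)\) has rank one. By weak\(^*\) continuity,
it vanishes on \(\B(H_t)\).

By Haagerup's theorem (see \cite{Smith}), the Haagerup tensor product
\(\B(H_t)\otimes_h\B(H_t)\) embeds isometrically into the completely bounded
maps on \(\B(H_t)\). Thus \(\sum_jM_{\bar f_j}^*\otimes M_{f'_j}\) has Haagerup
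norm zero, and the sum vanishes for every \(X\in V\).
\end{proof}

\section{A quantitative contraction in degree two}\label{sec:contraction}

\subsection{From positive functions to a chain map}
Fix a smooth function \(\theta:(0,\infty)\to[0,1]\), equal to \(1\) on
\((0,1]\) and to \(0\) on \([2,\infty)\). For a function
\(F:\Gamma\to(0,\infty)\) tending to infinity, put
\[
 \widetilde\chi_h(F)=\prod_{g\in\Gamma}\theta\Bigl(\frac{F(h)}{F(g)}\Bigr),
 \qquad
 \chi_h(F)=\frac{\widetilde\chi_h(F)}{\sum_{g}\widetilde\chi_g(F)}.
\]
The denominator is at least \(1\). Thus \((\chi_h(F))_h\) is a probability
vector, supported in
\[
 \Sigma(F)=\{h:F(h)\le2\min F\}.
\]
For a finite set \(E\subset\Gamma\), the same formulas with \(E\) in place of
\(\Gamma\) define smooth functions \(\chi_h^E\) on \((0,\infty)^E\), which are
homogeneous of degree zero. If \(\Sigma(F)\subset E\), then
\(\chi_h(F)=\chi_h^E(F|_E)\) for \(h\in E\).

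Let \(0<\varepsilon\le\frac12\). For \(\xi,\eta\in\Lambda\) and \(x\in\Gamma\),
define
\begin{equation}\label{eq:F}
 F_x(g)=\frac{P_x(\xi)}{P_g(\xi)}+\frac{P_x(\eta)}{P_g(\eta)}
 +\varepsilon\ch(x,g)\qquad(g\in\Gamma).
\end{equation}
For \(k\le2\), \(\bx=(x_0,\ldots,x_k)\in\Gamma^{k+1}\) and \(s\) in the standard
simplex \(\Delta^k\), put \(F_s=\sum_is_iF_{x_i}\). For
\(\bh\in\Gamma^{k+1}\), set
\begin{equation}\label{eq:Theta}
 \Theta_{\bx,\bh}(\xi,\eta)=\int_{\Delta^k}
 \chi_{h_0}(F_s)\,d\chi_{h_1}(F_s)\wedge\cdots\wedge d\chi_{h_k}(F_s).
\end{equation}
By \eqref{eq:conformal}, \(\Theta_{g\bx,g\bh}=g\Theta_{\bx,\bh}\).

Let \(\mathcal C_k\) be the free \(\A\)-module on \(\Gamma^{k+1}\), with the
diagonal action of \(\Gamma\) and the simplicial boundary \(\partial\). This
is a free resolution of \(\A\) over the algebraic crossed product
\(\A\rtimes\Gamma\).

\begin{lemma}\label{lem:chain}
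The formula \(T\bx=\sum_\bh\Theta_{\bx,\bh}\,\bh\) defines
\(\A\rtimes\Gamma\)-linear maps \(\mathcal C_k\to\mathcal C_k\) for \(k\le2\).
There are \(\A\rtimes\Gamma\)-linear maps
\(J_k:\mathcal C_k\to\mathcal C_{k+1}\) such that
\begin{equation}\label{eq:homotopy}
 \id-T=\partial J_2+J_1\partial\qquad\text{on }\mathcal C_2.
\end{equation}
\end{lemma}
\begin{proof}
Fix \(\bx\). The number \(F_s(x_0)\) is bounded independently of
\(s,\xi,\eta\), whereas \(F_s\ge\varepsilon\min_i\ch(x_i,\cdot)\). Hence all the
sets \(\Sigma(F_s)\) lie in one finite set. Only finitely many
\(\Theta_{\bx,\bh}\) are therefore nonzero, and each is a smooth function of
finitely many numbers \(P_g(\xi)\), \(P_g(\eta)\). Now \(P_g(\xi)\) is a smooth
function of \(\langle\xi,\dot g\rangle\), which stays in a compact subset of
the open unit disc. After a cutoff, Lemma~\ref{lem:calculus} gives
\(\Theta_{\bx,\bh}\in\A\).

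For \(c:\Gamma^{k+1}\to\C\), consider the form
\(W(c)=\sum_\bh c(\bh)\chi_{h_0}\,d\chi_{h_1}\wedge\cdots\wedge d\chi_{h_k}\).
Since \(\sum_h\chi_h=1\), we have \(dW(c)=W(c\circ\partial)\). Stokes' formula
gives \(\partial T=T\partial\). In degree zero, \(T\) preserves the
augmentation. The comparison theorem for free resolutions now gives
\eqref{eq:homotopy}.
\end{proof}

\subsection{The position of the minimum}
We next show that \(\Theta_{\bx,\bh}\) is determined by the values of \(F_s\)
near \(h_0\).

\begin{lemma}\label{lem:shape}
There are \(A\ge1\) and finite sets \(e\in E_0\subset E\subset\Gamma\),
independent of \(\varepsilon,\bx,s,\xi,\eta\), such that \(F=F_s\) has the
following properties.
\begin{enumerate}
\item[(i)] If \(F\) attains its minimum at \(g_0\), then
\(A^{-1}\ch(g_0,g)\le F(g)/F(g_0)\le A\ch(g_0,g)\) for all \(g\).
\item[(ii)] If \(h,h'\in\Sigma(F)\), then \(h^{-1}h'\in E_0\).
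\item[(iii)] If \(F(e)<2F(g)\) for every \(g\in E\), then \(\Sigma(F)\subset E\).
\end{enumerate}
\end{lemma}
\begin{proof}
With \(y=\dot g\), formula \eqref{eq:F} gives
\[
 (1-|y|^2)^{1/2}F(g)=\sum_jc_j\beta(u_j,y).
\]
There are at most five terms, \(c_j>0\), \(u_j\in\Gamma0\cup\Lambda\), and some
\(u_j\) lies in \(\Gamma0\). Suppose that \(c_0\) is the largest coefficient,
and put \(m=\sum_j(c_j/c_0)\beta(u_j,u_0)\in(0,10]\). The triangle inequality
for \(\beta^{1/2}\) gives
\[
 \sum_jc_j\beta(u_j,y)\approx c_0\bigl(m+\beta(u_0,y)\bigr).
\]
Put \(p=(1-m/20)u_0\in\mathbf B\). Since \(1-\langle u_0,y\rangle\) has
nonnegative real part, \(\beta(p,y)\approx m+\beta(u_0,y)\). Thus \(F\) is
comparable, with absolute constants, to a multiple of \(\ch(p,\cdot)\). The
point \(p\) lies on the geodesic from \(0\) to \(u_0\), so it is within
distance \(R\) of \(\Gamma0\) by (G1). Hence \(d(p,g_0)\lesssim1\), which
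proves (i). Assertion (ii) follows with \(E_0=\{g:\ch(e,g)\le8A^2\}\).

For (iii), choose \(\ell\) with \(4A^2e^{R-\ell}\le1\). Suppose that
\(d(e,g_0)>\ell\). By (G1), there is \(g\) with \(d(e,g)\le\ell+R\) and
\(d(g,g_0)\le d(e,g_0)-\ell+R\). Then (i) gives
\(F(g)\le2A^2e^{R-\ell}F(e)\le F(e)/2\). If instead \(d(e,g_0)\le\ell\), we use
\(\Sigma(F)\subset g_0E_0\). So \(E=\{g:d(e,g)\le\ell+R\}\,E_0\) satisfies (iii).
\end{proof}

\subsection{The coefficients in degree two}
The integral \eqref{eq:Theta} vanishes if \(F_{x_0},F_{x_1},F_{x_2}\) are
linearly dependent. Near their minimum, these functions are always close to
being dependent. If the minimum is not too far from \(\bx\), the last term of
\eqref{eq:F} is negligible. Otherwise, the three points \(x_i\) are seen from
the minimum in almost the same direction.

\begin{proposition}\label{prop:small}
Let \(\bx=(e,x_1,x_2)\) with \(x_1,x_2\in E_0\), and let \(\bh\in\Gamma^3\). If
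\(\Theta_{\bx,\bh}\ne0\), then \(\ch(e,h_0)^2\lesssim\varepsilon^{-1}\) and
\[
 \Theta_{\bx,\bh}(\xi,\eta)
 =\varphi_{h_0}(\xi)\varphi_{h_0}(\eta)\Theta'_{\bx,\bh}(\xi,\eta),
 \qquad\|\Theta'_{\bx,\bh}\|_\A\lesssim\varepsilon^{1/3}.
\]
The constants are independent of \(\varepsilon\) and \(\bh\).
\end{proposition}
\begin{proof}
Translate by \(h_0^{-1}\). We may then assume that \(h_0=e\), while
\(\bx=(x_0,x_1,x_2)\) is a triple of diameter \(\lesssim1\). By
\eqref{eq:peak}, the factor to be extracted becomes
\(\beta(\xi,x_0)^{2N}\beta(\eta,x_0)^{2N}\). Write \(\Theta=\Theta_{\bx,\bh}\).
By Lemma~\ref{lem:shape}(ii), \(h_1,h_2\in E_0\).

We first reduce to the fixed finite set \(E\). On the open set of
\(s\in\Delta^2\) where the hypothesis of Lemma~\ref{lem:shape}(iii) holds, we
have \(\chi_h(F_s)=\chi_h^E(F_s|_E)\) for \(h\in E\). Outside this set, both
\(\chi_e(F_s)\) and \(\chi_e^E(F_s|_E)\) vanish. Hence
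\[
 \Theta(\xi,\eta)=\Psi(F_{x_0}|_E,F_{x_1}|_E,F_{x_2}|_E),
\]
where \(\Psi\) is the smooth function on \(((0,\infty)^E)^3\) defined by
\eqref{eq:Theta} with \(\chi^E\) in place of \(\chi\). It depends only on
\(h_1,h_2\). Since the \(\chi_h^E\) are homogeneous, \(\Psi\) is unchanged when
its three arguments are multiplied by the same positive number. It vanishes
on linearly dependent triples, because the map \(s\mapsto(\chi_h^E)_h\) then
factors through a projective line.

We next examine the support of \(\Theta\). Put
\[
 \delta_i=(1-|\dot x_i|^2)^{1/2},\qquad\delta=\delta_0,\qquad
 z_i=1-\langle\xi,\dot x_i\rangle,\qquad z'_i=1-\langle\eta,\dot x_i\rangle.
\]
Then \(\delta_i\approx\delta=\ch(e,x_0)^{-1}\) and \(F_{x_i}\approx F_s\) for all
\(i\) and \(s\). If \(\Theta(\xi,\eta)\ne0\), then \(e\in\Sigma(F_s)\) for some
\(s\), and Lemma~\ref{lem:shape}(i) gives
\(F_s(e)\ch(e,x_0)\lesssim F_s(x_0)\lesssim1\). Therefore
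\[
 \frac{\delta_i}{|z_i|}+\frac{\delta_i}{|z'_i|}+\frac{\varepsilon}{\delta_i}
 =F_{x_i}(e)\lesssim\delta.
\]
Thus there is a constant \(c>0\) such that, wherever \(\Theta\ne0\),
\begin{equation}\label{eq:support}
 |z_i|,|z'_i|\ge c\quad(i=0,1,2),\qquad
 \lambda:=\varepsilon/\delta^2\lesssim1.
\end{equation}
The bound on \(\lambda\) is the first assertion.

Finally, \(|\dot x_i-\dot x_0|^2\le2\beta(x_i,x_0)\lesssim\delta^2\), so
\(\dot x_i=\dot x_0+\delta v_i\) with \(|v_i|\lesssim1\). Put
\(r_i=\delta_i/\delta\approx1\) and \(\alpha(u)=(P_g(u)^{-1})_{g\in E}\). Then
\[
 \delta^{-1}F_{x_i}|_E=G_i:=
 r_i\Bigl(\frac{\alpha(\xi)}{|z_i|}+\frac{\alpha(\eta)}{|z'_i|}\Bigr)
 +\frac{\lambda}{r_i}\,\alpha(\dot x_i).
\]
Regard the inner products of \(\xi\) and \(\eta\) with \(\dot x_0,v_1,v_2\) and
\(\dot g\), \(g\in E\), as independent complex variables. In these variables,
\(z_i=z_0-\delta\langle\xi,v_i\rangle\), and similarly for \(z'_i\). Let them
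range over a fixed bounded neighbourhood of their possible values, in which
those indexed by \(E\) stay in a compact subset of the open unit disc. Let
\(O\) be the part of this neighbourhood where all \(|z_i|,|z'_i|>c/3\).
Compare \((G_i)\) with the triples
\[
 G_i'=r_i\Bigl(\frac{\alpha(\xi)}{|z_i|}+\frac{\alpha(\eta)}{|z'_i|}\Bigr),
 \qquad
 G_i''=r_i\Bigl(\frac{\alpha(\xi)}{|z_0|}+\frac{\alpha(\eta)}{|z'_0|}\Bigr)
 +\frac{\lambda}{r_i}\,\alpha(\dot x_0).
\]
Both are linearly dependent at every point of \(O\), so
\(\Psi(G')=\Psi(G'')=0\). On \(O\), all three triples take values in a fixed
compact convex subset of \(((0,\infty)^E)^3\), and their derivatives of each
order are uniformly bounded. For each fixed \(n\),
\[
 \|G-G'\|_{C^n(O)}\lesssim\lambda,\qquad\|G-G''\|_{C^n(O)}\lesssim\delta.
\]
It follows that
\[
 \|\Psi(G)\|_{C^n(O)}\lesssim\min(\lambda,\delta)
 \le(\lambda\delta^2)^{1/3}=\varepsilon^{1/3}.
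\]
Multiply \(\Psi(G)\) by \(|z_0z'_0|^{-2N}\) and by a cutoff function supported
in \(O\), with uniformly bounded derivatives, that equals \(1\) at all possible
values satisfying \eqref{eq:support}. Lemma~\ref{lem:calculus} then gives the
required function \(\Theta'\).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:vanishing}}
By Lemma~\ref{lem:module}, an equivariant cochain \(c:\Gamma^{k+1}\to V\)
extends to an \(\A\rtimes\Gamma\)-linear map \(\mathcal C_k\to V\). For \(k=2\),
put
\[
 \|c\|=\max_{h_1,h_2\in E_0}\|c(e,h_1,h_2)\|.
\]
By Lemma~\ref{lem:shape}(ii), each \(T\bx\) involves only triples with
\(h_1,h_2\in h_0E_0\), and \(\|c(\bh)\|\le\|c\|\) for such triples. For \(\bx\)
as in Proposition~\ref{prop:small}, we therefore have
\[
 c(T\bx)=\sum_hM_{\varphi_h}^*X_hM_{\varphi_h},\qquad
 \|X_h\|\lesssim\varepsilon^{1/3}\|c\|,
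\]
where the sum runs over \(d(e,h)\lesssim\log(1/\varepsilon)\). Its norm is at
most \(\|\sum_hM_{\varphi_h}^*M_{\varphi_h}\|\max_h\|X_h\|\).
Proposition~\ref{prop:column} gives
\[
 \|c\circ T\|\lesssim\varepsilon^{1/3}\log(1/\varepsilon)\,\|c\|.
\]
Fix \(\varepsilon\) so small that \(\|c\circ T\|\le\frac12\|c\|\) for all \(c\).

Let \(c\) be a cocycle, and put \(c_j=c\circ T^j\). By \eqref{eq:homotopy} and
induction, each \(c_j\) is a cocycle and
\(c_j-c_{j+1}=c_j\circ J_1\circ\partial\). For every \(\bx\in\Gamma^3\), there
is \(C_\bx\) with
\(\|c_{j+1}(\bx)\|\le C_\bx\|c_j\|\le2^{-j}C_\bx\|c\|\). Hence
\(b=\sum_jc_j\circ J_1\) converges pointwise, and \(b\circ\partial=c\).\qed

\subsection{Proof of Theorem~\ref{thm:stability}}
By \eqref{eq:almost-invariant}, we may take \(\sigma=\sigma_t\), \(H=H_t\) and
\(\zeta=\nu/\|\nu\|_t\), with \(t\) small. For homomorphisms on \(\F\), write
\(\|\rho-\rho'\|_S=\max_{s\in S}\|\rho(s)-\rho'(s)\|\).

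We claim that there is an integer \(m\) with the following property. If
\(\pi:\F\to\U(D)\) and \(\rho:\F\to\U(\B(H)\otimes D)\) satisfy
\(\df(\pi)\le1/m\) and \(\|\rho-\sigma\otimes\pi\|_S\le1/m\), then there is
\(\rho':\F\to\U(\B(H)\otimes D)\) with
\begin{equation}\label{eq:newton}
 \|\rho'-\rho\|_S\le m\df(\rho),\qquad\df(\rho')\le\tfrac12\df(\rho).
\end{equation}
Otherwise, choose a counterexample \((D_m,\pi_m,\rho_m)\) for each \(m\). The
numbers \(d_m=\df(\rho_m)\) are positive and tend to zero. In
\[
 V=\ell_\infty(\B(H)\otimes D_m)/c_0(\B(H)\otimes D_m),
\]
the sequences \((\rho_m)\) and \((\sigma\otimes\pi_m)\) define the same
representation of \(\Gamma\). Conjugation by it extends \(\Ad\sigma\), so
\(H^2(\Gamma,V)=0\) by Theorem~\ref{thm:vanishing}.

Let \(\mathcal N\) be the kernel of \(\F\to\Gamma\). For \(r\in\mathcal N\), the
sequence \(d_m^{-1}(\rho_m(r)-1)\) is bounded, since \(r\) is a product of
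conjugates of relators and their inverses. Its class \(\psi(r)\in V\) is
skew-adjoint, and \(\psi:\mathcal N\to V\) is an equivariant additive
homomorphism. The sequence
\[
 H^1(\F,V)\longrightarrow\operatorname{Hom}(\mathcal N,V)^\Gamma
 \longrightarrow H^2(\Gamma,V)
\]
is exact, so \(\psi\) extends to a \(1\)-cocycle \(b:\F\to V\). Replace \(b\) by
its skew-adjoint part. For \(s\in S\), lift \(b(s)\) to a bounded skew-adjoint
sequence \((b_m(s))\), and put
\[
 \rho'_m(s)=\exp(-d_mb_m(s))\rho_m(s).
\]
As a function of \(w\in\F\), the class of
\(d_m^{-1}(\rho'_m(w)\rho_m(w)^{-1}-1)\) is a cocycle. It agrees with \(-b\) on
\(S\), hence everywhere. For \(r\in\mathcal R\), the class of
\(d_m^{-1}(\rho'_m(r)-1)\) is therefore \(-b(r)+\psi(r)=0\). Thus
\(\df(\rho'_m)=o(d_m)\) and \(\|\rho'_m-\rho_m\|_S=O(d_m)\). This contradiction
proves the claim.

If \(\df(\pi)\le1/(2m^2)\), apply \eqref{eq:newton} repeatedly, starting from
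\(\sigma\otimes\pi\). All the iterates stay within \(2m\df(\pi)\le1/m\) of
\(\sigma\otimes\pi\), and they converge to a representation of \(\Gamma\). For
larger defects, take \(\rho\) trivial. In both cases \eqref{eq:stability} holds
with \(C=4m^2\).\qed

\subsection{Proof of Theorem~\ref{thm:main}}
To apply Theorem~\ref{thm:stability} to a lifting problem, we need
approximate representations in the operator norm. They will come from the
following path.

\begin{proposition}\label{prop:path}
There are a Hilbert space \(\cF\), a unit vector \(\Omega\in\cF\) and unitary
representations \(U_\tau\), \(\tau>0\), of \(\Gamma\) on \(\cF\) such that, for
every \(g\), the map \(\tau\mapsto U_\tau(g)\) is norm continuous and
\(\langle U_\tau(g)\Omega,\Omega\rangle=\ch(e,g)^{-\tau}\). Moreover, \(U_N\) is
contained in a multiple of the regular representation.
\end{proposition}
\begin{proof}
Let \(\cF=\bigoplus_{p,q\ge0}\Sym^p\cH\otimes\Sym^q\overline\cH\). For
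\(\Ree z>0\), let \(a_p(z)\) be the Taylor coefficients of
\(w\mapsto(1-w)^{-z/2}\). They do not vanish, so they have holomorphic square
roots that are positive for real \(z\). For \(x\in\mathbf B\), put
\[
 c_z(x)=\bigoplus_{p,q}a_p(z)^{1/2}a_q(z)^{1/2}\,
 x^{\otimes p}\otimes\bar x^{\otimes q},\qquad\Omega=c_z(0).
\]
By polarization, these vectors are total for each \(z\). For \(\tau>0\), we
have \(\langle c_\tau(x),c_\tau(y)\rangle=\beta(x,y)^{-\tau}\). By
\eqref{eq:conformal}, the formula
\begin{equation}\label{eq:path}
 U_z(g)c_z(x)=P_{g^{-1}}(x)^zc_z(gx)
\end{equation}
defines a unitary representation when \(z=\tau\) is real. The coefficient of
the normalized vector \(c_\tau(x)\) is \(\ch(x,gx)^{-\tau}\). For \(\tau=N\),
it is summable by (G2), which gives the last assertion.

Fix \(g\), and let \(\tau=\Ree z\). The bounds below are locally uniform in
\(z\). By Stirling's formula, \(|a_p(z)|\approx a_p(\tau)\). Thus
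\(c_z(x)=B_zc_\tau(x)\), where \(B_z\) is diagonal, bounded and boundedly
invertible. For \(y\in\mathbf B\), contracting \(j\) tensor factors with \(y\)
shows that \(c_\tau(x)\mapsto\langle x,y\rangle^jc_\tau(x)\) defines an operator
of norm at most
\[
 |y|^j\sup_{p\ge j}\bigl(a_{p-j}(\tau)/a_p(\tau)\bigr)^{1/2}
 \lesssim(1+j)|y|^j.
\]
The same holds for \(\langle y,x\rangle^j\). Expanding in powers of these two
functions, we see that \(c_\tau(x)\mapsto P_{g^{-1}}(x)^{z-\tau}c_\tau(x)\)
defines a bounded operator \(B'_z\). Hence \(U_z(g)=B_zU_\tau(g)B'_zB_z^{-1}\)
is locally bounded in \(z\) and satisfies \eqref{eq:path}.

For \(|w|<1\), the vector \(U_z(g)c_z(wx)\) is holomorphic in \(z\) by
\eqref{eq:path}. It is also a power series in \(w,\bar w\) converging locally
uniformly in \((z,w)\). Its coefficients are therefore holomorphic in \(z\),
and so is \(U_z(g)(x^{\otimes p}\otimes\bar x^{\otimes q})\). A locally bounded
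operator function that is holomorphic on a total set of vectors is
holomorphic in norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(q:C^*(\F)\to C^*(\Gamma)\) be the quotient map. Since \(C^*(\F)\) has the
LP \cite{Kirchberg}, it suffices to find a u.c.p.\ section of \(q\). Put
\(D_0=\B(\cF)\otimes C^*(\F)\), and let \(I_0\) be the kernel of
\(\id\otimes q\).

We first lift the endpoint of the path. The action of \(\Gamma\) on
\(\partial\Gamma\) is amenable, so the full crossed product
\(C(\partial\Gamma)\rtimes\Gamma\) is separable and nuclear
\cite[Sections~4.3 and~5.3]{BO}. Evaluation along an orbit represents
\(C(\partial\Gamma)\) on \(\ell_2(\Gamma)\), covariantly for the regular
representation \(\lambda_\Gamma\). Hence the homomorphism
\(g\mapsto\lambda_\Gamma(g)\otimes g\) into
\(\B(\ell_2(\Gamma))\otimes C^*(\Gamma)\) extends to this crossed product. By
the Choi--Effros theorem \cite{CE}, it has a u.c.p.\ lift to
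\(\B(\ell_2(\Gamma))\otimes C^*(\F)\). Amplifying and compressing, we obtain a
u.c.p.\ map
\[
 \psi:C^*(\Gamma)\to D_0,\qquad(\id\otimes q)\psi(g)=U_N(g)\otimes g.
\]

Represent \(D_0\) faithfully, and take a Stinespring dilation \(\Pi\) of
\(\psi\). Thus \(\psi=p\Pi(\cdot)p\), where \(p\) is the unit of \(D_0\). Let
\(D\) be the \(C^*\)-algebra generated by \(D_0\) and \(\Pi(\Gamma)\), and let
\(I\) be the closed ideal of \(D\) generated by \(I_0\). Then \(pDp=D_0\) and
\(pIp=I_0\). Moreover, \((1-p)\Pi(g)p\in I\), because
\(p-\psi(g)^*\psi(g)\in I_0\). So \(p\) commutes with \(\Pi(\Gamma)\) modulo
\(I\). Fix \(0<\tau_0<N\), and put
\[
 u_s(\tau)=\bigl(U_\tau(s)U_N(s)^*\otimes1+(1-p)\bigr)\Pi(s)
 \qquad(s\in S,\ \tau_0\le\tau\le N).
\]
These are norm continuous paths in \(\U(D)\), and
\begin{equation}\label{eq:modulo}
 u_s(\tau)\equiv U_\tau(s)\otimes s+(1-p)\Pi(s)\pmod I.
\end{equation}
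They satisfy the relations \(\mathcal R\) modulo \(I\) for every \(\tau\), and
exactly for \(\tau=N\).

Let \(D_1\) be the separable \(C^*\)-algebra generated by these paths, and put
\(I_1=I\cap D_1\). Choose an approximate unit \((f_n)\) of \(I_1\) that is
quasicentral in \(D_1\) \cite[Theorem~1]{Arveson}. Its class \(f\) in
\(\ell_\infty(D_1)/c_0(D_1)\) commutes with \(D_1\), and \(fx=x\) for
\(x\in I_1\). Hence
\[
 \phi\otimes x\longmapsto\phi\bigl(\tau_0+(N-\tau_0)f\bigr)x
\]
defines a \(*\)-homomorphism \(C([\tau_0,N],D_1)\to\ell_\infty(D_1)/c_0(D_1)\).
It annihilates the \(I_1\)-valued functions that vanish at \(N\). The images of
the \(u_s\) therefore satisfy the relations \(\mathcal R\). Lift them to
sequences of unitaries. We obtain homomorphisms \(\pi_n:\F\to\U(D)\) with
\begin{equation}\label{eq:asymptotic}
 \df(\pi_n)\longrightarrow0,\qquad
 \operatorname{dist}\bigl(\pi_n(s)-u_s(\tau_0),I\bigr)\longrightarrow0.
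\end{equation}
The second limit holds because \(f_n\in I\).

Let \(\kappa>0\). Apply Theorem~\ref{thm:stability} to \(\pi_n\), obtaining
representations \(\rho_n\) of \(\Gamma\) in \(\B(H)\otimes D\). With
\(\omega_\zeta\) and \(\omega_\Omega\) the vector states, define u.c.p.\ maps
\(\Phi_n:C^*(\Gamma)\to C^*(\F)\) by
\[
 \Phi_n(a)=(\omega_\Omega\otimes\id)
 \bigl(p\,(\omega_\zeta\otimes\id)(\rho_n(a))\,p\bigr).
\]
By \eqref{eq:stability}, \eqref{eq:modulo} and \eqref{eq:asymptotic},
\[
 q\Phi_n(s)\longrightarrow
 \langle\sigma(s)\zeta,\zeta\rangle\ch(e,s)^{-\tau_0}\,s\qquad(s\in S).
\]
Letting \(\kappa\) and \(\tau_0\) tend to zero, we obtain u.c.p.\ maps
\(\Phi'_n\) with \(q\Phi'_n(s)\to s\) for all \(s\in S\). The generators then lie
in the multiplicative domain of the map that \((q\Phi'_n)_n\) induces into
\(\ell_\infty(C^*(\Gamma))/c_0(C^*(\Gamma))\). Hence \(q\Phi'_n\to\id\)
pointwise in norm. The liftable u.c.p.\ maps on a separable \(C^*\)-algebra
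form a point-norm closed set \cite[Theorem~6]{Arveson}, so \(q\) has a
u.c.p.\ section.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:amalgam}}
We construct a convex cocompact action in the complex case. The real case is
the same, with orthogonal groups in place of unitary groups.

Let \(\widehat\Gamma_i\subset\mathrm U(1,n_i)\) be the full preimage of
\(\pi_1(X_i)\), acting on \(L_i=\C^{1,n_i}\) with its Hermitian form
\([\cdot,\cdot]\). A lift of \(Y\) is the ball of a subspace \(W\subset L_i\) of
signature \((1,\dim_\C Y)\). Restriction to \(W\) identifies its stabilizer in
\(\widehat\Gamma_i\) with the full preimage \(\widehat\Gamma_0\) of \(\pi_1(Y)\)
in \(\mathrm U(W)\). Since \(Y\) is compact and embedded, distinct lifts of
\(Y\) are at distance at least some \(c>0\).

Consider the Bass--Serre tree of
\(\widehat\Gamma_1*_{\widehat\Gamma_0}\widehat\Gamma_2\). Each vertex carries a
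copy of \(L_1\) or \(L_2\), and each edge carries a copy of \(W\) contained in
the spaces at its two ends. Glue the vertex spaces along the edge spaces. For
vectors \(x,y\) in vertex spaces joined by a geodesic path with \(k\) edges,
set
\[
 [x,y]=[\mathrm{pr}_k\cdots\mathrm{pr}_1x,y],
\]
where \(\mathrm{pr}_j\) is the orthogonal projection onto the \(j\)-th edge
space from the preceding vertex space. Attaching one more vertex adds a
negative definite orthogonal summand. We thus obtain an invariant Hermitian
form with exactly one positive direction. After completion,
\(\pi_1(X_1)*_{\pi_1(Y)}\pi_1(X_2)\) acts on the associated complex hyperbolic
space.

Now let \(x,y\) be points of the balls of these two vertex spaces. Put
\(x_0=x\) and \(x_{k+1}=y\). For \(1\le j\le k\), let \(x_j\) be the point of
the \(j\)-th edge ball nearest to \(x_{j-1}\). The projection \(\mathrm{pr}_j\)
sends a unit lift of \(x_{j-1}\) to \(\ch(x_{j-1},x_j)\) times a unit lift of
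\(x_j\). Hence
\[
 \ch(x,y)=\prod_{j=1}^{k+1}\ch(x_{j-1},x_j).
\]
Since \(d(x_{j-1},x_j)\ge c\) for \(2\le j\le k\), there is \(c'>0\), depending
only on \(c\), with
\[
 d(x,y)\ge c'\sum_{j=1}^{k+1}d(x_{j-1},x_j)-2\log2.
\]
The sum is the length of a path from \(x\) to \(y\) in the universal cover of
\(X_1\cup_YX_2\). By the \v Svarc--Milnor lemma, the orbit maps are
quasi-isometric embeddings, and Theorem~\ref{thm:main} applies.\qed

\begin{remark}[Further groups]
The LP passes to subgroups, through the conditional expectation onto the
subgroup algebra. Theorem~\ref{thm:main} therefore covers every subgroup of a
convex cocompact group, finitely generated or not. We do not know whether
every hyperbolic group with the Haagerup property has the LP. Our proof of
Proposition~\ref{prop:waves} uses the power series expansion of
\(\beta^{-t}\), which is not available for a general conditionally negative
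definite function.
\end{remark}

\end{document}
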